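\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\dom}{\mathcal{O}}
\newcommand{\vr}{\varrho}
\newcommand{\vu}{\mathbf{u}}
\newcommand{\vm}{\mathbf{m}}
\newcommand{\vf}{\mathbf{f}}
\newcommand{\vb}{\mathbf{b}}
\newcommand{\vq}{\mathbf{q}}
\newcommand{\bs}{\boldsymbol{\sigma}}
\newcommand{\bpsi}{\boldsymbol{\psi}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\de}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\En}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\one}{\mathbf{1}}

\newtheorem{theorem}{Theorem}[section]
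\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}

\begin{document}

\title{Global weak martingale solutions\\ to multi-dimensional compressible Euler equations\\ with rough transport noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the isentropic Euler equations on the two- and three-dimensional torus, driven by a rough transport noise of Kraichnan type and by a stochastic force. For every initial state of finite energy, vacuum included, and for arbitrarily weak noise, we construct a global weak martingale solution satisfying the energy inequality, as a strong limit of viscous approximations. In three dimensions this covers every $\gamma\in(1,3)$ if the noise is rough enough. We also prove that bounded weak solutions are pathwise unique. Without the force, they exist for all bounded data away from vacuum, locally in time, and globally with high probability if the noise is strong.
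\end{abstract}

\section{Introduction}

Let $\dom=(\R/2\pi\Z)^d$ with $d\in\{2,3\}$. We consider an inviscid gas in $\dom$ which is stirred by a random incompressible velocity field. Its density $\vr$ and velocity $\vu$ solve
\begin{equation}\label{euler}
\left\{\begin{aligned}
&\de\vr+\Div(\vr\vu)\,\de t+\sqrt\kappa\sum_l\bs_l\cdot\nabla\vr\circ\de B_l=0,\\
&\de(\vr\vu)+\big[\Div(\vr\vu\otimes\vu)+\nabla p\big]\de t+\sqrt\kappa\sum_l\bs_l\cdot\nabla(\vr\vu)\circ\de B_l=\vr\vf\,\de W,
\end{aligned}\right.
\end{equation}
with the pressure law
\[
p=\vr^\gamma,\qquad\gamma>1 .
\]
Here $W$ and the $B_l$ are independent real Wiener processes and $\kappa>0$. The field $\sum_l\bs_l\,\de B_l$ is that of Kraichnan \cite{K}. It is white in time, divergence free, and has H\"older regularity just below $\alpha\in(0,1)$ in space. Formally it conserves mass, momentum and energy.

Our starting point is the work of Brze\'zniak, Dhariwal and Zatorska \cite{BDZ}. They treated the case $\kappa=0$, $d=3$, $1<\gamma<3$, with the degenerate viscous term $\Div(\vr\nabla\vu)$ added to the momentum equation, and proved sequential stability of weak martingale solutions. Li and Zhang \cite{LZ} then constructed such solutions for the symmetric stress. In these papers, as in the deterministic theory \cite{BD,MV,VY}, compactness comes from the viscosity through the Bresch--Desjardins entropy, and the noise is a perturbation to be controlled. Our aim is to show that the noise can itself supply the compactness, so that the viscosity may vanish everywhere and not only on vacuum.

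\medskip
For the Euler equations in one dimension, the vanishing viscosity limit is obtained by compensated compactness \cite{DiP,LPS}, and Berthelin and Vovelle \cite{BV} extended this to stochastic forcing. No substitute is known for $d\ge2$. Convex integration gives weak solutions with the energy inequality for special, and even dense, sets of data, but these solutions are not unique \cite{DS,CDK,CVY}. Non-uniqueness of weak solutions persists under a stochastic force \cite{BFH20}. Transport noise was introduced in the viscous compressible system by Breit, Feireisl, Hofmanov\'a and Zatorska \cite{BFHZ}, see also \cite{BFHM}. For the Euler system with transport noise, Boadi, Breit and Moyo \cite{BBM} constructed dissipative measure-valued solutions. To our knowledge, existence of genuine weak solutions with the energy inequality for arbitrary data has been open for $d\geq2$, with or without noise, and no noise was known to make bounded weak solutions unique.

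\medskip
For viscous incompressible flows, strong transport noise prevents blow-up with high probability \cite{FL,A}. The effect used here is a different one, the anomalous regularization of the Kraichnan model. It was found by Coghi and Maurelli \cite{CM} for the two-dimensional incompressible Euler equations. Galeati, Grotto and Maurelli \cite{GGM} showed that a passive scalar gains almost $1-\alpha$ derivatives in mean square; see \cite{R} for the torus. Lemma \ref{lem-weight} below is a version of their estimate. Our uniqueness proof follows the negative Sobolev norm method of \cite{CM,BGM}.

\medskip
The main difficulty in the existence proof is that the energy bounds the flux of \eqref{euler} only in $L^1$, whereas the regularization is an $L^2$ effect. We therefore apply it to compactly supported functions of $(\vr,\vu)$. These do not satisfy conservation laws. However, the non-conservative products in their equations are controlled by $H^{1/2}$ norms, which the noise dominates when $\alpha<1/2$. To close the estimate we use a whole family of such functions, obtained from a single one by the Galilean and scaling symmetries of the Euler equations. This has two effects. The size of the velocity drops out of the estimate, and the viscous error terms add up to the dissipation of energy. The outcome is a bound for
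\[
\vr^{\gamma/2}\quad\text{in}\quad L^2\big(\Omega\times(0,T);H^\beta(\dom)\big),\qquad\beta<1-\alpha,
\]
together with a bound for the velocity away from vacuum. It replaces the Bresch--Desjardins estimate. The kinetic energy may still concentrate. We show that this leaves no trace in the momentum equation by renormalizing in the velocity, an idea of Lacroix-Violet and Vasseur \cite{LV}.

Section \ref{sec-main} contains the assumptions and the results. The a priori estimates are derived in Section \ref{sec-apriori}, and the passage to the limit is carried out in Section \ref{sec-existence}. Section \ref{sec-bounded} deals with bounded solutions. Two auxiliary lemmas are proved in the Appendices.

\section{The main results}\label{sec-main}

The Lebesgue measure on $\dom$ is normalized to have mass one, and $\|\cdot\|_q$ is the norm of $L^q(\dom)$. We write $\vm=\vr\vu$, $U=(\vr,\vm)$ and
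\[
F_j(U)=(m_j,\ \vm u_j+p\,\mathbf e_j),\qquad G(U)=(0,\vr\vf),\qquad E(U)=\frac{|\vm|^2}{2\vr}+\frac{\vr^\gamma}{\gamma-1}.
\]
We set $F(0)=0$ and $E(0)=0$, and $E=\infty$ at all other points with $\vr\le0$. The total energy is $\En(U)=\int_\dom E(U)\,\de x$.

\begin{assumption}\label{ass-data}
The initial state $U^0=(\vr^0,\vm^0)$ is deterministic and $\En(U^0)<\infty$. The force $\vf\in L^\infty(\dom;\R^d)$ is deterministic.
\end{assumption}

\begin{assumption}\label{ass-noise}
We have $0<\alpha<1/2$, and $(\bs_l)$ is an enumeration of the fields
\[
|k|^{-d/2-\alpha}\,\mathbf e_{k,j}\cos(k\cdot x),\qquad |k|^{-d/2-\alpha}\,\mathbf e_{k,j}\sin(k\cdot x),\qquad k\in\Z^d\setminus\{0\},\quad1\le j\le d-1,
\]
where $(\mathbf e_{k,j})_j$ is an orthonormal basis of $k^\perp$.
\end{assumption}

Let $P_k$ be the orthogonal projection onto $k^\perp$. Then $\sum_l\|\bs_l\|_\infty^2<\infty$, and by the symmetries of the lattice there is $\nu_0>0$ with
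\begin{equation}\label{nu0}
\sum_l\bs_l(x)\otimes\bs_l(x)=\sum_{k\ne0}|k|^{-d-2\alpha}P_k=2\nu_0\mathbb I .
\end{equation}
We use the It\^o form of \eqref{euler}, in which the Stratonovich correction is $\kappa\nu_0\Delta U$. From now on, summation over $l$ is implied.

\begin{definition}[Martingale solution]\label{def-sol}
A martingale solution of \eqref{euler} consists of a stochastic basis satisfying the usual conditions, independent Wiener processes $W,B_l$ on it, and an adapted process $U$ such that, almost surely,
\begin{itemize}
\item[(i)] $U$ is weakly continuous on $[0,\infty)$ with values in $L^\gamma\times L^{2\gamma/(\gamma+1)}$, and $\En(U)$ is locally bounded in time;
\item[(ii)] for all $t\geq0$ and $\Psi\in C^\infty(\dom;\R^{1+d})$,
\begin{equation}\label{weak}
\begin{split}
\langle U(t),\Psi\rangle={}&\langle U^0,\Psi\rangle+\int_0^t\big[\langle F(U),\nabla\Psi\rangle+\kappa\nu_0\langle U,\Delta\Psi\rangle\big]\de s\\
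&+\sqrt\kappa\int_0^t\langle U,\bs_l\cdot\nabla\Psi\rangle\,\de B_l+\int_0^t\langle G(U),\Psi\rangle\,\de W .
\end{split}
\end{equation}
\end{itemize}
If this holds up to a stopping time $\tau$, we speak of a solution on $[0,\tau]$.
\end{definition}

\begin{theorem}[Global existence]\label{thm-existence}
Let Assumptions \ref{ass-data} and \ref{ass-noise} hold, let $\kappa>0$ be arbitrary, and suppose that
\begin{equation}\label{range}
d(\gamma-1)<2\gamma(1-2\alpha).
\end{equation}
Then \eqref{euler} has a martingale solution which satisfies, almost surely for all $t\ge0$,
\begin{equation}\label{energy-ineq}
\En(U(t))\le\En(U^0)+\frac12\int_0^t\!\!\int_\dom\vr|\vf|^2\,\de x\,\de s+\int_0^t\!\!\int_\dom\vm\cdot\vf\,\de x\,\de W .
\end{equation}
For all $T>0$, $\beta<1-\alpha$ and $\phi\in C^1_c(\{\vr>0\})$ we have
\begin{equation}\label{regularity}
\vr^{\gamma/2},\ \phi(U)\in L^2\big(\Omega\times(0,T);H^\beta(\dom)\big).
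\end{equation}
Moreover, every sequence of solutions of the viscous problem \eqref{approx} with $\eps\to0$ and $R\to\infty$ has a subsequence converging in law to such a solution, in the strong topology of $L^1((0,T)\times\dom)$ for every $T$.
\end{theorem}

\begin{theorem}[Pathwise uniqueness]\label{thm-uniqueness}
Let Assumptions \ref{ass-data} and \ref{ass-noise} hold, and let $\gamma>1$, $\kappa>0$ and $M>0$. Consider two solutions on $[0,\tau]$ with the same stochastic basis, Wiener processes and initial state. If both satisfy $\vr\le M$ and $|\vm|\le M\vr$ on $[0,\tau]$, then they coincide there almost surely.
\end{theorem}

\begin{theorem}[Bounded solutions]\label{thm-bounded}
Let Assumption \ref{ass-noise} hold with $\alpha<1/4$, and let $\gamma>1$, $\kappa>0$, $\vf=0$. Let $U^0\in L^\infty(\dom)$ with $\inf\vr^0>0$. On any stochastic basis carrying the $B_l$ there are a stopping time $\tau$ and a solution on $[0,\tau]$ such that
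\begin{equation}\label{box}
\tfrac12\inf\vr^0\le\vr\le2\sup\vr^0,\qquad\max_i|m_i|\le\|\vm^0\|_\infty+1 .
\end{equation}
We have $\tau>0$ almost surely, and $\Prob(\tau<\infty)\le C/\kappa$ with $C$ independent of $\kappa$.
\end{theorem}

\begin{remark}
For $d=3$, condition \eqref{range} reads $\gamma(1+4\alpha)<3$, so every exponent in the range $1<\gamma<3$ of \cite{BDZ} is reached for small $\alpha$. For $d=2$ it reads $2\alpha\gamma<1$. Since $\beta>1/2$ is allowed in \eqref{regularity}, at almost every time the solution has no jump discontinuity across a hypersurface. Theorem \ref{thm-uniqueness} allows vacuum and needs no entropy condition, in contrast with \cite{DS,CDK}.
\end{remark}

\begin{remark}
Add to \eqref{euler} the viscous term $\nu\Div(\vr\nabla\vu)$ of \cite{BDZ}. Consider weak solutions on a common basis, with the same initial state, which satisfy the energy inequality and the bounds of Theorem \ref{thm-uniqueness} uniformly in $\nu$. Then $\E\int_0^T\|\nu\vr\nabla\vu\|_2^2\,\de t\le C\nu$. By Proposition \ref{prop-stability} they converge in $L^2(\Omega\times(0,T)\times\dom)$, at the rate $\sqrt\nu$, to the bounded solution of \eqref{euler}. Here the uniform bounds are an assumption.
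\end{remark}

\begin{remark}
We do not prove uniqueness in the class of finite energy solutions. The estimates degenerate as $\kappa\to0$, so they say nothing about the deterministic Euler equations.
\end{remark}

\section{A priori estimates}\label{sec-apriori}

Assumptions \ref{ass-data} and \ref{ass-noise} are in force from now on. For $0<\beta<1$ we use the seminorm
\[
[h]_\beta^2=\iint_{\dom\times\dom}\frac{|h(x)-h(y)|^2}{|x-y|^{d+2\beta}}\,\de x\,\de y\simeq\sum_{n\in\Z^d}|n|^{2\beta}|\hat h(n)|^2
\]
and the elementary inequalities
\begin{equation}\label{elementary}
\Big|\int_\dom g\,\partial_jh\,\de x\Big|\le C[g]_{1/2}[h]_{1/2},\qquad[gh]_\beta\le\|g\|_\infty[h]_\beta+\|h\|_\infty[g]_\beta .
\end{equation}
In this section all constants are independent of the parameters $\eps\in(0,1]$ and $R\ge1$ introduced below.

\subsection{The approximate system}

Put $r=\log\vr$ and $c(\vr)=\vr^{(\gamma-1)/2}$. Fix a smooth $\vartheta:\R\to[0,1]$ which equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$, and let
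\[
\chi=\vartheta\Big(\frac{|\vu|^2+c(\vr)^2}{R^2}\Big)\,\vartheta\Big(-\frac rR\Big).
\]
We truncate the flux in a way which preserves the energy. The entropy variables
\[
V=E'(U)=\Big(\frac{\gamma}{\gamma-1}\vr^{\gamma-1}-\frac12|\vu|^2,\ \vu\Big)
\]
are coordinates on $\{\vr>0\}$, and $F_j=\nabla_V(pu_j)$. We define $F^R_j=\nabla_V(\chi pu_j)$. Explicitly,
\begin{equation}\label{FR}
F^R=\big(\vr\vb,\ \vm\otimes\vb+p\Pi\big),\qquad\vb=\Big(\chi+\frac{\partial_r\chi}\gamma\Big)\vu,\qquad\Pi_{ij}=\chi\delta_{ij}+u_j\,\partial_{u_i}\chi,
\end{equation}
where $\chi$ is regarded as a function of $(r,\vu)$. Note that $|\vb|\le C|\vu|$ and $|\Pi|\le C$. Extended by zero, $F^R$ and $\chi$ are smooth and compactly supported in $\R^{1+d}$. The approximate problem is
\begin{equation}\label{approx}
\de U+\Div F^R(U)\,\de t+\sqrt\kappa\,\bs_l\cdot\nabla U\,\de B_l=(\eps+\kappa\nu_0)\Delta U\,\de t+\chi G(U)\,\de W,\qquad U(0)=U^0_R .
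\end{equation}
The state $U^0_R$ has density $\min\{\max\{\vr^0,1/R\},R\}$. Its velocity is $\vu^0$ where $\vr^0\ge1/R$ and $|\vu^0|\le R$, and zero elsewhere. As $R\to\infty$ we have $U^0_R\to U^0$ in $L^1$ and $\En(U^0_R)\to\En(U^0)$. The viscous term $\eps\Delta\vm=\eps\Div(\vr\nabla\vu+\vu\otimes\nabla\vr)$ is that of \cite{BDZ}, supplemented by the momentum flux of the diffusing mass.

\begin{lemma}\label{lem-approx}
Problem \eqref{approx} has a unique adapted solution, which belongs to $L^2(\Omega;C([0,T];L^2)\cap L^2(0,T;H^1))$ for every $T$. It takes values in a compact convex set $\K_R\subset\{\vr>0\}$ depending only on $R$. If $\phi$ is smooth near $\K_R$, then $h=\phi(U)$ satisfies
\begin{equation}\label{chain}
\de h+\sqrt\kappa\,\bs_l\cdot\nabla h\,\de B_l=\big[(\eps+\kappa\nu_0)\Delta h+S\big]\de t+Q\,\de W,
\end{equation}
where $Q=\chi\,\phi'(U)\cdot G$ and
\begin{equation}\label{source}
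S=-\phi'(U)\cdot\Div F^R(U)-\eps\sum_j\phi''(U)(\partial_jU,\partial_jU)+\tfrac12\chi^2\phi''(U)(G,G).
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem-approx}]
By \eqref{nu0}, for $h\in H^1$ we have
\[
2(\eps+\kappa\nu_0)\langle\Delta h,h\rangle+\kappa\sum_l\|\bs_l\cdot\nabla h\|_2^2=-2\eps\|\nabla h\|_2^2 .
\]
Since $F^R$ and $\chi G$ are bounded and Lipschitz in $U$, the coefficients of \eqref{approx} are monotone, coercive and of linear growth in the triple $H^1\subset L^2\subset H^{-1}$. The theorem of Krylov and Rozovskii \cite{KR} gives existence and uniqueness in the stated class.

To obtain \eqref{chain} for $\phi\in C^2$ with bounded second derivative, mollify \eqref{approx} in $x$, apply the It\^o formula pointwise, and remove the mollification using $U\in L^2(0,T;H^1)$. By \eqref{nu0}, the terms of order $\kappa$ add up to $\kappa\nu_0\Delta h$.

Let $\K_R$ be the convex hull of $\operatorname{supp}\chi$ and $\{1/R\le\vr\le R,\ |\vu|\le R\}$. Let $\theta$ be an affine function with $\theta\le0$ on $\K_R$. Take for $\phi$ a convex function of $\theta$ which vanishes exactly for $\theta\le0$. Then $Q=0$ and $S\le0$, so $\int_\dom\phi(U)\,\de x$ remains zero. Hence $U$ takes values in $\K_R$, and \eqref{chain} extends to all $\phi$ smooth near $\K_R$.
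\end{proof}

If $\phi(U)=\Phi(r,\vu)$, then \eqref{FR} gives
\begin{equation}\label{flux-rv}
\phi'(U)\cdot\Div F^R(U)=\vb\cdot\nabla h+\partial_r\Phi\,\Div\vb+\vr^{-1}\nabla_\vu\Phi\cdot\Div(p\Pi),
\end{equation}
while the second derivatives of $r$ and $\vu$ with respect to $U$ are
\begin{equation}\label{hess-rv}
r''(\partial_jU,\partial_jU)=-(\partial_jr)^2,\qquad\vu''(\partial_jU,\partial_jU)=-2\,\partial_jr\,\partial_j\vu .
\end{equation}

\subsection{The energy equality}

\begin{lemma}\label{lem-energy}
The total mass is conserved, and
\begin{equation}\label{energy}
\de\En(U)+\eps\int_\dom\big(\vr|\nabla\vu|^2+\gamma\vr^\gamma|\nabla r|^2\big)\de x\,\de t=\frac12\int_\dom\chi^2\vr|\vf|^2\,\de x\,\de t+\int_\dom\chi\,\vm\cdot\vf\,\de x\,\de W .
\end{equation}
Consequently $\E\sup_{t\le T}\En(U)^q\le C_{q,T}$ for all $q\geq1$, and
\begin{equation}\label{dissipation}
\eps\,\E\int_0^T\!\!\int_\dom\big(\vr|\nabla\vu|^2+\vr^\gamma|\nabla r|^2\big)\de x\,\de t\le C(1+T\|\vf\|_\infty^2).
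\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem-energy}]
Take $\phi=\vr$ and $\phi=E$ in \eqref{chain} and integrate over $\dom$. The flux does not contribute to the energy, because $V\cdot\partial_jF^R_j=\partial_j(V\cdot F^R_j-\chi pu_j)$. The last integrand in \eqref{energy} satisfies $|\int_\dom\chi\vm\cdot\vf\,\de x|^2\le C\En(U)$, so the moment bounds follow from the Burkholder--Davis--Gundy and Young inequalities.
\end{proof}

\subsection{The smoothing effect of the noise}

A direct computation gives
\[
\sum_l\big|\widehat{\bs_l\cdot\nabla h}(n)\big|^2=\sum_{k\ne0}|k|^{-d-2\alpha}|P_kn|^2\,|\hat h(n+k)|^2 .
\]
We combine this with \eqref{nu0} and $P_k(n+k)=P_kn$. For a weight $w\ge0$ with $\sum_nw(n)|n|^2|\hat h(n)|^2<\infty$ we obtain
\begin{equation}\label{generator}
\sum_nw(n)\Big(\sum_l\big|\widehat{\bs_l\cdot\nabla h}(n)\big|^2-2\nu_0|n|^2|\hat h(n)|^2\Big)=\sum_n\G w(n)\,|\hat h(n)|^2,
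\end{equation}
where
\[
\G w(n)=\sum_{k\ne0}|k|^{-d-2\alpha}|P_kn|^2\big(w(n+k)-w(n)\big).
\]

\begin{lemma}\label{lem-weight}
For every $s\in(0,1]$ there are $N_s\ge1$ and $c_s>0$ such that the weight $w_s(n)=\max\{|n|,N_s\}^{-2s}$ satisfies
\[
\G w_s(n)\le-c_s|n|^{2-2\alpha}w_s(n)\qquad\text{for all }n\in\Z^d .
\]
\end{lemma}

The proof is in Appendix \ref{app-weight}. Fix $\beta\in(1/2,1-\alpha)$, let $s=1-\alpha-\beta$, and let $\mathsf K$ be the Fourier multiplier with symbol $w_s$. Its kernel differs from a periodic Riesz kernel by a trigonometric polynomial, so it is integrable. Hence
\begin{equation}\label{Kbounds}
\|\mathsf Kh\|_\infty\le C\|h\|_\infty,\qquad[\mathsf Kh]_{\beta'}\le C[h]_{\beta'}\quad(0<\beta'<1).
\end{equation}

\begin{lemma}\label{lem-smoothing}
Let $h$, $S$, $Q$ be as in Lemma \ref{lem-approx}. For every bounded stopping time $\tau$,
\[
\frac\kappa C\,\E\int_0^\tau[h]_\beta^2\,\de t\le\|h(0)\|_2^2+\E\int_0^\tau\Big(2\int_\dom S\,\mathsf Kh\,\de x+\|Q\|_2^2\Big)\de t,
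\]
where $C$ depends only on $d$, $\alpha$ and $\beta$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem-smoothing}]
Apply the It\^o formula to $\sum_nw_s(n)e^{-\delta|n|^2}|\hat h(n)|^2$ and take expectations. Discard the value at time $\tau$ and the non-positive contribution of $\eps\Delta h$. Now let $\delta\to0$. The source term converges because $S$ is integrable and $\mathsf Ke^{\delta\Delta}h\to\mathsf Kh$ boundedly almost everywhere. The terms of order $\kappa$ converge because $h\in L^2(\Omega\times(0,T);H^1)$. By \eqref{generator} and Lemma \ref{lem-weight}, their limit has the integrand $\kappa\sum_n\G w_s(n)|\hat h(n)|^2\le-\kappa[h]_\beta^2/C$.
\end{proof}

\subsection{A substitute for the Bresch--Desjardins estimate}

For two states with $\vr\ge\vr'>0$ we set
\[
\dd(U,U')=\dd(U',U)=\vr^\gamma\min\Big\{1,\ \Big|\log\frac{\vr}{\vr'}\Big|^2+\frac{|\vu-\vu'|^2}{c(\vr)^2}\Big\}.
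\]
It is immediate that
\begin{equation}\label{d-controls}
\big|\vr^{\gamma/2}-(\vr')^{\gamma/2}\big|^2\le C\,\dd(U,U'),\qquad|\phi(U)-\phi(U')|^2\le C_\phi\,\dd(U,U')
\end{equation}
for $\phi\in C^1_c(\{\vr>0\})$. Writing $\vr_*=\max\{\vr(x),\vr(y)\}$, we define
\[
\D_\beta=\iint\frac{\dd(U(x),U(y))}{|x-y|^{d+2\beta}}\,\de x\,\de y,\qquad\N=\iint\frac{(1+c(\vr_*))\,\dd(U(x),U(y))}{|x-y|^{d+1}}\,\de x\,\de y .
\]
Both are bounded by $C_R\|U\|_{H^1}^2$, so their expected time integrals are finite.

\begin{proposition}\label{prop-key}
There is a constant $C$, independent also of $\kappa$ and $T$, such that
\[
\kappa\,\E\int_0^T\D_\beta\,\de t\le C\Big(1+T\|\vf\|_\infty^2+\E\int_0^T\N\,\de t\Big).
\]
\end{proposition}

For the proof we cover the state space by cells. For $a=(\vr_a,\vu_a)\in(0,\infty)\times\R^d$ let $c_a=c(\vr_a)$ and
\[
z_a(U)=(z_0,z')=\Big(\log\frac\vr{\vr_a},\ \frac{\vu-\vu_a}{c_a}\Big)\in\R^{1+d},\qquad\de\pi(a)=\vr_a^{\gamma-1}c_a^{-d}\,\de\vr_a\,\de\vu_a .
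\]
For fixed $U$, the change of variables $a\mapsto z=z_a(U)$ gives
\begin{equation}\label{pi}
\de\pi(a)=\vr^\gamma e^{-\gamma z_0}\,\de z .
\end{equation}
Let $\mathsf B=\{|z|\le3\}$. Put $\dd_a(U,U')=\min\{1,|z_a(U)-z_a(U')|^2\}$ if $z_a(U)$ or $z_a(U')$ lies in $\mathsf B$, and $\dd_a(U,U')=0$ otherwise. If $H$ is Lipschitz and supported in $\mathsf B$, then
\begin{equation}\label{Na}
[H(z_a(U))]_{1/2}^2\le C\operatorname{Lip}(H)^2\,\N_a,\qquad\N_a:=\iint\frac{\dd_a(U(x),U(y))}{|x-y|^{d+1}}\,\de x\,\de y .
\end{equation}
Finally, let $g(z)=\vartheta(|z|^2)\,(1,z)\in\R^{2+d}$.

\begin{lemma}\label{lem-cells}
We have
\begin{equation}\label{cells}
\D_\beta\le C\int[g(z_a(U))]_\beta^2\,\de\pi(a),\qquad\int(1+c_a)\,\N_a\,\de\pi(a)\le C\N .
\end{equation}
Moreover, regard $\vb$ and $\Pi$ as functions of $z=z_a(U)$, and let $\vb_a$ be the value of $\vb$ at $z=0$. Then, uniformly in $a$,
\begin{equation}\label{bPi}
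\|\vb-\vb_a\|_{C^2(\mathsf B)}\le C(1+c_a),\qquad\|\Pi\|_{C^2(\mathsf B)}\le C .
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem-cells}]
Fix two states with $\vr\ge\vr'$, and write $\dd(U,U')=\vr^\gamma\min\{1,\ell^2\}$, with $\ell^2$ the sum in the definition of $\dd$. Whenever $\vr_a\simeq\vr$ we have $|z_a(U)-z_a(U')|\simeq\ell$.

For $|z|\le1$ and any $\tilde z$ we have $|g(z)-g(\tilde z)|\ge\min\{1,|z-\tilde z|\}/C$. This is clear if the first component of $g(\tilde z)$ is at most $1/2$, and otherwise $\tilde z$ is a Lipschitz function of $g(\tilde z)$. We integrate over the set $\{a:|z_a(U)|\le1\}$. On it $\vr_a\simeq\vr$, and by \eqref{pi} its measure is comparable to $\vr^\gamma$. This gives the first inequality in \eqref{cells}.

The set where $\dd_a(U,U')\ne0$ has measure at most $C\vr^\gamma$, and on it $c_a\le Cc(\vr)$. If $\ell\le1$, then on this set $\vr_a\simeq\vr$, and so $\dd_a\le C\ell^2$. Hence $\int(1+c_a)\dd_a\,\de\pi\le C(1+c(\vr))\dd$ in all cases, which gives the second inequality.

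By \eqref{FR}, $\vb/R$ and $\Pi$ are smooth functions of $\vu/R$, $c(\vr)/R$ and $r/R$, with derivatives bounded uniformly in $R$. On $\mathsf B$, the first and second $z$-derivatives of these three arguments are $O((1+c_a)/R)$. If $\mathsf B$ meets the support of $\chi$, then $1+c_a\le CR$. This proves \eqref{bPi}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-key}]
Fix $a$ and write $z=z_a(U)$. We apply Lemma \ref{lem-smoothing} to each component of $h_a=g(z)$. By \eqref{flux-rv}, the flux term in \eqref{source} is
\begin{align*}
\phi'(U)\cdot\Div F^R(U)&=\vb\cdot\nabla h_a+\partial_{z_0}g\,\Div\vb+c_ae^{-z_0}\,\nabla_{z'}g\cdot\Div\big(e^{\gamma z_0}\Pi\big)\\
&=\vb_a\cdot\nabla h_a+(1+c_a)\sum_{i,j}A_{ij}(z)\,\partial_jz_i .
\end{align*}
The functions $A_{ij}$ are supported in $\{|z|\le\sqrt2\}$. By \eqref{bPi} they are bounded in $C^1$, uniformly in $a$.

Since $\vb_a$ is constant and $\mathsf K$ is a symmetric multiplier, $\int_\dom(\vb_a\cdot\nabla h_a)\,\mathsf Kh_a\,\de x=0$. In the other terms we may replace $z_i$ by $H_i(z)=\vartheta(|z|^2/4)z_i$, which is supported in $\mathsf B$. Then \eqref{elementary}, \eqref{Kbounds} and \eqref{Na} give
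\[
\Big|\int_\dom A_{ij}(z)\,\mathsf Kh_a\;\partial_jH_i(z)\,\de x\Big|\le C\big([A_{ij}(z)]_{1/2}+[h_a]_{1/2}\big)[H_i(z)]_{1/2}\le C\N_a .
\]
By \eqref{hess-rv}, the remaining terms of $S$, and also $|Q|^2$, are bounded pointwise by
\[
e_a:=C\,\one_{\{z\in\mathsf B\}}\Big(\eps|\nabla r|^2+\frac{\eps|\nabla\vu|^2+|\vf|^2}{c_a^2}\Big).
\]
Since $\|\mathsf Kh_a\|_\infty\le C$, Lemma \ref{lem-smoothing} yields
\[
\frac\kappa C\,\E\int_0^T[h_a]_\beta^2\,\de t\le\|h_a(0)\|_2^2+C\,\E\int_0^T\Big((1+c_a)\N_a+\int_\dom e_a\,\de x\Big)\de t .
\]
We integrate this with respect to $\pi$. By \eqref{pi} and $\vr^\gamma/c(\vr)^2=\vr$,
\[
\int\|h_a(0)\|_2^2\,\de\pi\le C\En(U^0_R),\qquad\int e_a\,\de\pi\le C\big(\eps\vr^\gamma|\nabla r|^2+\eps\vr|\nabla\vu|^2+\vr|\vf|^2\big).
\]
The claim now follows from \eqref{cells}, \eqref{dissipation} and the conservation of mass.
\end{proof}

\subsection{Uniform estimates}

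Let $\omega=(\gamma-1)\beta/(2\beta-1)$. We claim that, for every $\delta\in(0,1)$,
\begin{equation}\label{NbyD}
\N\le\delta\D_\beta+C_\delta\int_\dom\big(\vr^\gamma+\vr^{\gamma+\omega}\big)\de x .
\end{equation}
Indeed, the pairs $(x,y)$ with $(1+c(\vr_*))|x-y|^{2\beta-1}\le\delta$ contribute at most $\delta\D_\beta$. For the other pairs we may assume by symmetry that $\vr_*=\vr(x)$. We use $\dd\le\vr(x)^\gamma$ and integrate in $y$. Their contribution is at most $C_\delta\int_\dom\vr^\gamma(1+c(\vr))^{1+1/(2\beta-1)}\de x$, and \eqref{NbyD} follows.

Condition \eqref{range} says exactly that
\begin{equation}\label{subcritical}
\omega<2\beta\gamma/d\qquad\text{for all $\beta<1-\alpha$ close enough to $1-\alpha$.}
\end{equation}

\begin{lemma}\label{lem-uniform}
If $\omega<2\beta\gamma/d$, then
\[
\E\int_0^T\Big(\D_\beta+\N+\int_\dom\vr^{\gamma+\omega}\,\de x\Big)\de t\le C_T .
\]
\end{lemma}

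\begin{proof}[Proof of Lemma \ref{lem-uniform}]
By \eqref{d-controls} and the Gagliardo--Nirenberg inequality for $\vr^{\gamma/2}$,
\[
\int_\dom\vr^{\gamma+2\beta\gamma/d}\,\de x\le C\big(\D_\beta+\En(U)\big)\,\En(U)^{2\beta/d}.
\]
Since $\omega<2\beta\gamma/d$, the H\"older and Young inequalities give an exponent $q$ such that, for every $\delta'>0$,
\[
\int_\dom\vr^{\gamma+\omega}\,\de x\le\delta'\D_\beta+C_{\delta'}(1+\En(U))^q .
\]
Insert this and \eqref{NbyD} into Proposition \ref{prop-key}, choosing first $\delta$ and then $\delta'$ small in terms of $\kappa$. The term $\E\int_0^T\D_\beta\,\de t$ is finite and can be absorbed. Lemma \ref{lem-energy} bounds the rest.
\end{proof}

\subsection{A substitute for the Mellet--Vasseur estimate}

We have no higher integrability of the kinetic energy. The next lemma shows that large velocities nevertheless do not contribute to the convective term. Let $\Theta_N(\vu)=(1-\vartheta(|\vu|^2/N^2))\,\vu$ for $N\geq1$.

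\begin{lemma}\label{lem-large}
Assume \eqref{range}. For every $\bpsi\in C^\infty(\dom;\R^d)$ and $T>0$,
\[
\lim_{N\to\infty}\ \sup_{\eps,R}\ \E\sup_{t\le T}\Big|\int_0^t\!\!\int_\dom\vr\,\Theta_N(\vu)\otimes\vb:\nabla\bpsi\,\de x\,\de s\Big|=0 .
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem-large}]
Choose $\beta$ as in \eqref{subcritical}. For $h=\vr\Theta_N(\vu)$, equation \eqref{chain} holds with $Q=\chi\vr\,\Theta_N'(\vu)\vf$ and
\[
S=-\Div(h\otimes\vb)-\Theta_N'(\vu)\Div(p\Pi)-\eps\vr\sum_j\Theta_N''(\partial_j\vu,\partial_j\vu)+\tfrac12\chi^2\vr\,\Theta_N''(\vf,\vf).
\]
We test this equation with $\bpsi$. The first term of $S$ produces the quantity to be estimated, so we have to show that all the other terms are small. Note that
\[
|\Theta_N|\le|\vu|\one_{\{|\vu|>N\}},\qquad|\Theta_N'|\le C\one_{\{|\vu|>N\}},\qquad|\Theta_N''|\le C/N .
\]
Thus $\|h\|_1+\|Q\|_1\le C\En(U)/N$. By Lemma \ref{lem-energy} and the Burkholder--Davis--Gundy inequality, every term except the one with the pressure is $O(1/N)$ in $L^1(\Omega;C[0,T])$.

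We integrate the pressure term by parts. When the derivative falls on $\bpsi$, the result is bounded by a constant times
\[
\int_\dom p\,\one_{\{|\vu|>N\}}\,\de x\le2L^{\gamma-1}N^{-2}\En(U)+L^{-\omega}\int_\dom\vr^{\gamma+\omega}\,\de x,\qquad L=N^{1/\gamma}.
\]
By Lemmas \ref{lem-energy} and \ref{lem-uniform}, the expected time integral of this tends to zero uniformly.

It remains to bound integrals of the form $I=\int_\dom\psi\,p\,\Pi\,\partial_j[\Theta_N'(\vu)]\,\de x$, where we suppress the components. Let $\zeta$ be a smooth function supported in $\{|z|\le1\}$ with $\int\zeta(z)e^{-\gamma z_0}\de z=1$. By \eqref{pi} we have $p=\int\zeta(z_a(U))\,\de\pi(a)$. Therefore, with $z=z_a(U)$,
\[
I=\int\!\!\int_\dom\psi\,\zeta(z)\,\Pi\;\partial_j[H_a(z)]\,\de x\,\de\pi(a),\qquad H_a(z)=\vartheta(|z|^2/4)\big(\Theta_N'(\vu_a+c_az')-\Theta_N'(\vu_a)\big).
\]
We have $\operatorname{Lip}(H_a)\le Cc_a/N$. By \eqref{bPi} and \eqref{Na},
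\[
[\psi\,\zeta(z)\Pi]_{1/2}^2\le C\big(\N_a+|\{x:z\in\mathsf B\}|\big).
\]
Hence \eqref{elementary}, \eqref{Na}, \eqref{cells} and \eqref{pi} give
\[
|I|\le\frac CN\int c_a\big(\N_a+|\{x:z\in\mathsf B\}|\big)\de\pi(a)\le\frac CN\Big(\N+\int_\dom c(\vr)\vr^\gamma\,\de x\Big).
\]
Since $\omega>(\gamma-1)/2$, Lemma \ref{lem-uniform} shows that $\E\int_0^T|I|\,\de t\le C/N$.
\end{proof}

\section{Existence of martingale solutions and the proof of Theorem \ref{thm-existence}}\label{sec-existence}

Assume \eqref{range}. Let $\eps_n\to0$ and $R_n\to\infty$, and let $U_n$ be the corresponding solutions of \eqref{approx}. We write $\chi_n,\vb_n,\Pi_n$ for the associated coefficients, evaluated at $U_n$.

\subsection{Tightness of density and momentum}

\begin{lemma}\label{lem-tight}
The laws of $U_n$ are tight on the Polish space
\[
\mathcal X=L^1_{\rm loc}([0,\infty);L^1(\dom))\cap C([0,\infty);H^{-5}(\dom)).
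\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem-tight}]
It suffices to work on a fixed interval $[0,T]$. We have $|U|+|F^R(U)|\le C(1+E(U))$ and $L^1\subset H^{-2}$. So \eqref{approx}, Lemma \ref{lem-energy} and the Kolmogorov criterion show that $U_n$ is bounded in $L^1(\Omega;C^{1/4}([0,T];H^{-4}))$.

For $L\ge1$ let $\phi_L(U)$ be $U$ multiplied by a smooth cut-off which is compactly supported in $\{\vr>0\}$ and equals $1$ on $\{1/L\le\vr\le L,\ |\vu|\le L\}$. Since $|\vm|^2\le2\vr E$, there is $\delta>0$ with
\[
|U-\phi_L(U)|\le CL^{-\delta}(1+E(U)).
\]
For each $L$, the sequence $\phi_L(U_n)$ is bounded in $L^2(\Omega\times(0,T);H^\beta)$, by \eqref{d-controls} and Lemma \ref{lem-uniform}. Consequently
\[
\lim_{t\to0}\ \sup_n\ \E\,\|U_n-e^{t\Delta}U_n\|_{L^1((0,T)\times\dom)}=0 .
\]
Given $\eta>0$, the Chebyshev inequality provides $M$ and $t_k\to0$ such that each $U_n$ lies, with probability at least $1-\eta$, in the set
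\[
\big\{U:\ \|U\|_{C^{1/4}([0,T];H^{-4})}\le M,\quad\|U-e^{t_k\Delta}U\|_{L^1((0,T)\times\dom)}\le1/k\ \text{ for all }k\big\}.
\]
By the Arzel\`a--Ascoli theorem, this set is totally bounded in $L^1((0,T)\times\dom)$ and in $C([0,T];H^{-5})$.
\end{proof}

We apply the Skorokhod theorem to the joint laws of $(U_n,W,(B_l))$. After passing to a subsequence and to a new probability space, we obtain copies $(U_n,W_n,(B_{l,n}))$ which converge almost surely to some $(U,W,(B_l))$. The convergence holds in $\mathcal X$ for the first component and locally uniformly for the others. The copies satisfy \eqref{approx}, \eqref{energy} and all the estimates of Section \ref{sec-apriori}. The increments of $W_n$ and $B_{l,n}$ are independent of the past of all three components, and this property passes to the limit. So $W$ and the $B_l$ are independent Wiener processes for the augmented filtration generated by $(U,W,(B_l))$.

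The functional $\En$ is convex and lower semicontinuous on $H^{-5}$. Hence $\E\sup_{t\le T}\En(U)<\infty$, which gives Definition \ref{def-sol}(i). In particular $\vm=0$ where $\vr=0$, and we put $\vu=0$ there. The sequence $U_n$ is uniformly integrable, so $U_n\to U$ in $L^1(\Omega\times(0,T)\times\dom)$. We may assume that it also converges almost everywhere. Then \eqref{regularity} follows from \eqref{d-controls}, \eqref{subcritical}, Lemma \ref{lem-uniform} and the Fatou lemma.

\subsection{Convergence of the pressure and of the convective term}

At almost every point where $\vr>0$ we have $\vu_n\to\vu$, and for large $n$ also $\chi_n=1$, $\vb_n=\vu_n$ and $\Pi_n=\mathbb I$. At almost every point where $\vr=0$ we have $\vr_n\to0$ and $\vm_n\to0$. Recall that $|\vb_n|\le C|\vu_n|$ and $|\Pi_n|\le C$, and that $p(\vr_n)$ is uniformly integrable by Lemma \ref{lem-uniform}. The Vitali theorem therefore gives, in $L^1(\Omega\times(0,T)\times\dom)$,
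\begin{equation}\label{limits}
\chi_nU_n\to U,\qquad\chi_n^2\vr_n\to\vr,\qquad\vr_n\vb_n\to\vm,\qquad p(\vr_n)\Pi_n\to p(\vr)\mathbb I .
\end{equation}
For fixed $N$ the function $\vu-\Theta_N(\vu)$ is bounded, so in the same space
\[
\vr_n\big(\vu_n-\Theta_N(\vu_n)\big)\otimes\vb_n\to\vr\big(\vu-\Theta_N(\vu)\big)\otimes\vu .
\]
As $N\to\infty$, the right-hand side tends to $\vr\vu\otimes\vu$ by dominated convergence. Together with Lemma \ref{lem-large} this shows that, for every smooth $\bpsi$,
\begin{equation}\label{convective}
\lim_{n\to\infty}\E\sup_{t\le T}\Big|\int_0^t\!\!\int_\dom\big(\vm_n\otimes\vb_n-\vr\vu\otimes\vu\big):\nabla\bpsi\,\de x\,\de s\Big|=0 .
\end{equation}

\subsection{Passage to the limit in the equations}

\begin{proof}[Proof of Theorem \ref{thm-existence}]
We use \cite[Lemma 2.1]{DGT}. It states that if the Wiener processes converge uniformly in probability, and the adapted integrands converge in probability in $L^2(0,T;\ell^2)$, then the stochastic integrals converge in probability in $L^2(0,T)$. The integrands in \eqref{energy} and in the weak form of \eqref{approx} converge in this sense. Indeed, they are bounded linear functions of $U_n$ or $\chi_nU_n$ in $L^1(\dom)$, and these converge in $L^2(\Omega\times(0,T);L^1)$ by \eqref{limits} and Lemma \ref{lem-energy}.

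The drift terms converge by \eqref{limits} and \eqref{convective}, and $\eps_n\langle U_n,\Delta\Psi\rangle\to0$. So \eqref{weak} holds for almost every $t$, and by continuity for every $t$. In the same way, dropping the dissipation in \eqref{energy} and using the lower semicontinuity of $\En$, we obtain \eqref{energy-ineq} first for almost every $t$ and then for every $t$.
\end{proof}

\section{Bounded solutions and the proofs of Theorems \ref{thm-uniqueness} and \ref{thm-bounded}}\label{sec-bounded}

\subsection{Pathwise uniqueness}

\begin{proposition}\label{prop-stability}
Let $F^*$ and $G^*$ be Lipschitz in $U$ on a compact set $\K\subset\R^{1+d}$, uniformly in $x$. Let $U_1,U_2$ be adapted and $\K$-valued on $[0,\tau]$, with the same initial state. Suppose that $U_i$ satisfies \eqref{weak} on $[0,\tau]$ with $F^*(U_i)+\mathcal R_i$ and $G^*(U_i)$ in place of $F(U)$ and $G(U)$. Then
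\[
\E\int_0^{T\wedge\tau}\|U_1-U_2\|_2^2\,\de t\le C_T\,\E\int_0^{T\wedge\tau}\|\mathcal R_1-\mathcal R_2\|_2^2\,\de t .
\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop-stability}]
Let $Y=U_1-U_2$, $\mathcal R=\mathcal R_1-\mathcal R_2$ and $w^N=\min\{w_{1/2},Nw_1\}$. If $w\le\tilde w$ and $w(n)=\tilde w(n)$, then $\G w(n)\le\G\tilde w(n)$. So Lemma \ref{lem-weight} gives
\[
\G w^N(n)\le-c'|n|^{2-2\alpha}w^N(n),
\]
with $c'>0$ independent of $N$.

Apply the It\^o formula to each $|\hat Y(n)|^2$, take expectations, and sum with the weights $w^N(n)$. All the series converge absolutely, because $w^N(n)\le N|n|^{-2}$ and $Y$ is bounded. Since $|n|w^N(n)\le1$ and $w^N\le1$, the flux and the force contribute at most $C(\|Y\|_2^2+\|\mathcal R\|_2^2)$ to the drift. We use \eqref{generator} and let $N\to\infty$. By monotone convergence,
\[
\E\|Y(t\wedge\tau)\|_{H^{-1/2}}^2+\kappa\,\E\int_0^{t\wedge\tau}[Y]_{1/2-\alpha}^2\,\de s\le C\,\E\int_0^{t\wedge\tau}\big(\|Y\|_2^2+\|\mathcal R\|_2^2\big)\de s .
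\]
Since $\alpha<1/2$, we have $\|Y\|_2^2\le\delta[Y]_{1/2-\alpha}^2+C_\delta\|Y\|_{H^{-1/2}}^2$ for every $\delta>0$. The Gronwall lemma finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-uniqueness}]
The set $\{0\le\vr\le M,\ |\vm|\le M\vr\}$ is compact and convex, and $F$ has a bounded gradient in its interior. Apply Proposition \ref{prop-stability} with $\mathcal R_i=0$, and use the weak continuity in time.
\end{proof}

\subsection{The maximum estimate}

Let the assumptions of Theorem \ref{thm-bounded} hold, and fix $\beta\in(3/4,1-\alpha)$. Let $\mathcal P\subset\R^{1+d}$ be the box defined by \eqref{box}. Fix $R$ so large that $\chi=1$ near $\mathcal P$ and $U^0_R=U^0$. Constants may now depend on $R$, but not on $\eps$ or $T$. For the solution $U_\eps$ of \eqref{approx} we put
\[
Z_T=\E\int_0^T[U_\eps]_\beta^2\,\de t .
\]
Since $U_\eps$ takes values in $\K_R$, we have $[U_\eps]_\beta^2\le C\D_\beta$ and $\N\le C\D_\beta$. Proposition \ref{prop-key} with $\vf=0$ therefore gives a number $\kappa_0\geq1$ such that
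\begin{equation}\label{Z-large}
Z_T\le C/\kappa\qquad\text{for all }T>0,\ \kappa\ge\kappa_0 .
\end{equation}
For arbitrary $\kappa$, we use Proposition \ref{prop-key} and \eqref{NbyD} with some $\beta'\in(\beta,1-\alpha)$ in place of $\beta$. They give $\E\int_0^1[U_\eps]_{\beta'}^2\,\de t\le C_\kappa$. Interpolating with the bound in $L^\infty$, we get
\begin{equation}\label{Z-small}
Z_T\le C_\kappa T^{1-\beta/\beta'}\qquad\text{for }T\le1 .
\end{equation}

The next lemma is proved by a De Giorgi iteration. Such iterations were used for uniformly parabolic stochastic equations in \cite{HWW}. Here the coercivity comes from Lemma \ref{lem-smoothing} and holds only in expectation.

\begin{lemma}\label{lem-DG}
The probability that $U_\eps$ fails to be $\mathcal P$-valued on $[0,T]$ is at most $C_\kappa Z_T$. The constant $C_\kappa$ is bounded for $\kappa\ge1$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem-DG}]
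The box $\mathcal P$ is a finite intersection of half-spaces $\{\theta\le2\}$, where $\theta$ is affine and $\theta(U^0)\le0$. We fix one of them and write $\theta$ for $\theta(U_\eps)$. This function is bounded, and it solves \eqref{chain} with $Q=0$ and $S=-\Div\vq$, where $\|\vq\|_\infty\le C$ and $[\vq]_\beta\le C[U_\eps]_\beta$. Its mean is conserved and non-positive. Hence the measure of $\{\theta\le1\}$ is at all times bounded below by a positive constant.

Let $\psi$ be smooth and convex, with $\psi=0$ on $(-\infty,0]$ and $\psi'=1$ on $[1/2,\infty)$. For $j\ge0$ put
\[
k_j=2-2^{-j},\qquad\psi_j(\theta)=2^{-j}\psi\big(2^j(\theta-k_j)\big),\qquad h_j=\psi_j(\theta),\qquad A_j=\{x:\theta>k_j\}.
\]
For $j\ge1$, the functions $h_j$ and $2^{-j}\psi_j'(\theta)$ vanish outside $A_j$, and they are Lipschitz functions of $h_{j-1}$, uniformly in $j$. Moreover, $h_{j-1}\ge2^{-j}/C$ on $A_j$. For $\lambda>1$ and $J\ge1$, let $\tau_J$ be the minimum of $T$ and the first time at which $\int_\dom h_j\,\de x\ge\lambda^{-j}$ for some $1\le j\le J$. Set
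\[
Y_j=\E\int_\dom h_j(\tau_J)\,\de x,\qquad D_j=\E\int_0^{\tau_J}[h_j]_\beta^2\,\de t .
\]
Note that $D_0\le CZ_T$. The constants $C$ below do not depend on $\lambda$, $j$ or $J$, and they are bounded for $\kappa\ge1$.

\textbf{Step 1. The energy at level $j$.} Let $1\le j\le J$. The function $h_j$ solves \eqref{chain} with $h_j(0)=0$, $Q=0$ and $S=-\psi_j'(\theta)\Div\vq-\eps\psi_j''(\theta)|\nabla\theta|^2$. Integration over $\dom$ gives
\[
Y_j+\eps\,\E\int_0^{\tau_J}\!\!\int_\dom\psi_j''(\theta)|\nabla\theta|^2\,\de x\,\de t=\E\int_0^{\tau_J}\!\!\int_\dom\vq\cdot\nabla\psi_j'(\theta)\,\de x\,\de t,
\]
while Lemma \ref{lem-smoothing} and \eqref{Kbounds} give
\[
\frac\kappa CD_j\le\E\int_0^{\tau_J}\!\!\int_\dom\Big(2\,\vq\cdot\nabla\big(\psi_j'(\theta)\mathsf Kh_j\big)+C\eps\psi_j''(\theta)|\nabla\theta|^2\Big)\de x\,\de t .
\]
Both $\psi_j'(\theta)$ and $\psi_j'(\theta)\mathsf Kh_j$ vanish outside $A_j$. By \eqref{elementary} and \eqref{Kbounds}, their seminorms $[\,\cdot\,]_\beta$ are at most $C2^j[h_{j-1}]_\beta$. Lemma \ref{lem-support} therefore yields
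\begin{equation}\label{DG1}
Y_j+D_j\le C^j\,\E\int_0^{\tau_J}[U_\eps]_\beta^{1/3}\,[h_{j-1}]_\beta\,|A_j|^{1/3}\,\de t .
\end{equation}

\textbf{Step 2. The measure of the level sets.} Up to time $\tau_J$ we have $|A_j|\le C2^j\lambda^{-(j-1)}$. The function $h_{j-1}$ vanishes on $\{\theta\le1\}$. So the Sobolev--Poincar\'e inequality, with the exponent $6/(3-2\beta)$, gives $|A_j|^{1-2\beta/3}\le C4^j[h_{j-1}]_\beta^2$. Together these imply
\[
|A_j|\le C^j\lambda^{-2\beta(j-1)/3}\,[h_{j-1}]_\beta^2 .
\]
We insert this into \eqref{DG1} and use the H\"older inequality. For some constant $C_1$,
\begin{equation}\label{DG2}
Y_j+D_j\le C_1^j\,\lambda^{-2\beta(j-1)/9}\,Z_T^{1/6}D_{j-1}^{5/6}.
\end{equation}

\textbf{Step 3. The iteration.} Let $\mu=C_1^6\lambda^{-4\beta/3}$. As $\beta>3/4$, we can fix $\lambda$ so large that $\lambda\mu\le1/2$. Choose $L$ with $D_0\le LZ_T$ and $L^{1/6}\ge\lambda^{2\beta/9}\mu^{-5/6}$. By induction, \eqref{DG2} gives $Y_j+D_j\le L\mu^jZ_T$ for $1\le j\le J$. Therefore
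\[
\Prob(\tau_J<T)\le\sum_{j=1}^J\lambda^jY_j\le LZ_T .
\]
Let $J\to\infty$. Outside an event of probability at most $LZ_T$ we have $\int_\dom h_j\,\de x\le\lambda^{-j}$ for all $j\geq1$ and $t\le T$, and hence $\theta\le2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-bounded}]
We apply Proposition \ref{prop-stability} with $F^*=F^R$, $\K=\K_R$ and the residuals $-\eps\nabla U_\eps$. By \eqref{dissipation}, $\E\int_0^T\|\eps\nabla U_\eps\|_2^2\,\de t\le C\eps$. So $U_\eps$ converges in $L^2(\Omega\times(0,T)\times\dom)$, for every $T$, to an adapted $\K_R$-valued process $U$. The limit satisfies \eqref{weak} with $F^R$ in place of $F$, and thus has a version which is continuous in $H^{-2}$.

Let $\tau$ be the exit time of $U$ from the set of $\mathcal P$-valued functions. This set is closed in $H^{-2}$, so $\tau$ is a stopping time and $U$ is $\mathcal P$-valued on $[0,\tau]$. Since $F^R=F$ on $\mathcal P$, the process $U$ solves \eqref{euler} on $[0,\tau]$.

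Along a subsequence, $U_\eps\to U$ in $L^2((0,T)\times\dom)$ almost surely. If infinitely many of these $U_\eps$ are $\mathcal P$-valued on $[0,T]$, then $\tau\ge T$. Lemma \ref{lem-DG} thus gives $\Prob(\tau<T)\le C_\kappa\sup_\eps Z_T$. By \eqref{Z-small}, $\tau>0$ almost surely. By \eqref{Z-large}, $\Prob(\tau<\infty)\le C/\kappa$ for $\kappa\ge\kappa_0$. For $\kappa<\kappa_0$ this bound is trivial once $C\ge\kappa_0$.
\end{proof}

\appendix

\section{A Lyapunov function for the noise}\label{app-weight}

\begin{proof}[Proof of Lemma \ref{lem-weight}]
Let $w(n)=|n|^{-2s}$ for $n\ne0$. The value $w(0)$ plays no role in $\G w(n)$, because $P_{-n}n=0$. With $e=n/|n|$ we have
\[
|n|^{2s+2\alpha-2}\,\G w(n)=|n|^{-d}\sum_{k\ne0,-n}H_e(k/|n|),\qquad H_e(\xi)=\frac{|P_\xi e|^2}{|\xi|^{d+2\alpha}}\big(|e+\xi|^{-2s}-1\big).
\]
Since $|P_\xi e|\le\min\{1,|e+\xi|/|\xi|\}$ and $s\le1$, we have $|H_e(\xi)|\le C|\xi|^{-d-2\alpha}\min\{1,|\xi|\}$. This bound is integrable because $0<\alpha<1/2$, and $H_e$ is continuous away from $0$ and $-e$. So, as $|n|\to\infty$, the Riemann sums converge uniformly in $e$ to
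\[
I=\int_{\R^d}H_e(\xi)\,\de\xi=\int_{\R^d}\frac{|e\wedge y|^2}{|y-e|^{d+2+2\alpha}}\big(|y|^{-2s}-1\big)\,\de y,
\]
which does not depend on $e$. On $\{|y|<1\}$ we substitute $y\mapsto y/|y|^2$, under which $|y-e|$ becomes $|y-e|/|y|$. This gives
\[
I=-\int_{|y|>1}\frac{|e\wedge y|^2}{|y-e|^{d+2+2\alpha}}\big(|y|^{2s}-1\big)\big(|y|^{-2s}-|y|^{2\alpha-2-d}\big)\,\de y<0,
\]
since $2s<d+2-2\alpha$. Choose $N_s\geq1$ such that $\G w(n)\le\frac I2|n|^{2-2\alpha}w(n)$ for $|n|>N_s$.

For such $n$ we have $w_s(n)=w(n)$, and $w_s\le w$ away from the origin, so $\G w_s(n)\le\G w(n)$. At each of the finitely many $n$ with $0<|n|\le N_s$, the function $w_s$ attains its maximum, and there is $k$ with $P_kn\ne0$ and $|n+k|>N_s$. Hence $\G w_s(n)<0$ there. Finally, $\G w_s(0)=0$.
\end{proof}

\section{A consequence of the H\"older inequality}

\begin{lemma}\label{lem-support}
Let $3/4<\beta<1$, $\vq\in L^\infty\cap H^\beta(\dom)$, and let $h\in H^1(\dom)$ vanish outside a set $A$. Then
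\[
\Big|\int_\dom\vq\cdot\nabla h\,\de x\Big|\le C\|\vq\|_\infty^{2/3}\,[\vq]_\beta^{1/3}\,[h]_\beta\,|A|^{1/3}.
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem-support}]
Let $\Delta_N$, for dyadic $N\ge1$, be Littlewood--Paley projections, and let $\tilde\Delta_N$ be slightly enlarged ones. The integral equals $\sum_N\int_\dom\Delta_N\vq\cdot\nabla\tilde\Delta_Nh\,\de x$. Interpolation between $L^2$ and $L^\infty$ gives
\[
\|\Delta_N\vq\|_6\le CN^{-\beta/3}\|\vq\|_\infty^{2/3}[\vq]_\beta^{1/3}.
\]
The difference $h(\cdot-y)-h$ vanishes outside a set of measure at most $2|A|$, so $\|h(\cdot-y)-h\|_{6/5}\le C|A|^{1/3}|y|^\beta[h]_\beta$. The operator $\nabla\tilde\Delta_N$ is the convolution with $N^{d+1}\Gamma(N\,\cdot)$, where $\Gamma$ is a Schwartz function of mean zero. Hence
\[
\|\nabla\tilde\Delta_Nh\|_{6/5}\le CN^{1-\beta}|A|^{1/3}[h]_\beta .
\]
It remains to note that $\sum_NN^{1-4\beta/3}<\infty$.
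\end{proof}

\end{document}
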